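\documentclass[10pt, a4paper, fleqn]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prob}[theo]{Problem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\title{The hard-core model mixes optimally on all trees exactly below activity $(500+225\sqrt{5})/64$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $T$ be a tree with $n$ vertices and $\lambda > 0$. The Glauber dynamics of the hard-core model samples an independent set $I$ of $T$ with probability proportional to $\lambda^{|I|}$ by updating one vertex at a time. We prove that it has relaxation time $O(n)$ and mixing time $O(n \log n)$ on all trees, of arbitrary degrees, if and only if $\lambda < (500+225\sqrt{5})/64 = 15.67\ldots$, and we find the corresponding threshold for every maximum degree. The first bound was known for $\lambda < e^2$, the second only if in addition the degrees are bounded. The proof extends a correlation estimate from single vertices to vertex subsets.
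\end{abstract}

\section{Introduction}

Let $G = (V, E)$ be a graph with $n$ vertices and $\lambda > 0$. The hard-core model with activity $\lambda$ gives each independent set $I$ of $G$ the probability
\begin{align}
\mu(I) = \lambda^{|I|} / Z(G),
\end{align}
where $Z(G)$ is the sum of the weights $\lambda^{|I|}$. An \emph{update} of a vertex $v$ removes $v$ from the current set and then, if no neighbor of $v$ is in the set, inserts $v$ with probability $\lambda/(1+\lambda)$. The \emph{Glauber dynamics} updates a uniformly random vertex in each step. Its relaxation time $\trel$ is the inverse of its spectral gap. Its mixing time $\tmix(\varepsilon)$ is the number of steps needed to come within total variation distance $\varepsilon$ of $\mu$ from every initial set, and $\tmix = \tmix(1/4)$. The orders $n$ for $\trel$ and $n \log n$ for $\tmix$ are the best one can hope for \cite{hayes2007}. The following question goes back to \cite{efthymiou2023, chen2024}.

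\begin{prob}
\label{prob:trees}
For which $\lambda$ do all trees satisfy $\trel = O(n)$ and $\tmix = O(n \log n)$, with constants that depend only on $\lambda$?
\end{prob}

Martinelli, Sinclair, and Weitz \cite{martinelli2007} prove both bounds for complete regular trees and every $\lambda$. Restrepo, \v{S}tefankovi\v{c}, Vera, Vigoda, and Yang \cite{restrepo2014} construct other trees on which they fail for large $\lambda$. Efthymiou, Hayes, \v{S}tefankovi\v{c}, and Vigoda \cite{efthymiou2023} obtain $\trel = O(n)$ on all trees for $\lambda \leq 1.3$ and conjecture it for $\lambda < e - 1$. The best result so far is due to Chen, Yang, Yin, and Zhang \cite{chen2024}: the bound holds for $\lambda < e^2 = 7.38\ldots$ and fails for $\lambda > 28.15$. They ask for the critical value.

Both papers prove $\tmix = O(n \log n)$ only for bounded degrees; in general the relaxation time gives $O(n^2)$. A proof of $O(n \log n)$ for arbitrary degrees and $\lambda \leq 0.44$ was withdrawn in \cite{efthymiou2023}. As reported there, Z.~Chen observed that the usual tools, entropy tensorization and the modified log-Sobolev inequality, do not hold with uniform constants even on stars.

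We solve Problem \ref{prob:trees}, together with its restriction to any maximum degree. For $D \in \{3, 4, \ldots\} \cup \{\infty\}$ we put
\begin{align}
d = \min\{D-1, 5\}, \qquad \Lambda_D = \frac{d^{d/2}}{(\sqrt{d}-1)^{d+1}}. \label{eq:threshold}
\end{align}
Thus $\Lambda_3 = 28.14\ldots$, $\Lambda_4 = 18.09\ldots$, $\Lambda_5 = 16$, and $\Lambda_D = (500+225\sqrt{5})/64$ for $6 \leq D \leq \infty$. This is the activity at which the model on the infinite $d$-ary tree meets the Kesten-Stigum bound \cite{kesten1966}. Theorem \ref{theo:main} shows that each of the two bounds holds on all forests of maximum degree at most $D$ if and only if $\lambda < \Lambda_D$.

Parts of our argument resemble Trinks' proof of the Merrifield-Simmons conjecture for bipartite graphs \cite{trinks2010}. Write $G_{-A}$ for $G$ without the vertices of $A$, and $N(A)$ for the set of neighbors of $A$. The term
\begin{align}
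\Delta(G, A, B) = Z(G_{-A}) \cdot Z(G_{-B}) - Z(G) \cdot Z(G_{-A-B})
\end{align}
is $-Z(G)^2$ times the covariance of the events that $A$ and $B$ are unoccupied. For $\lambda = 1$, Trinks finds its sign for two vertices by treating vertex subsets. He splits according to the occupied part $W$ of a subset and deletes the neighbors of $W$, which gives terms of the same kind in a smaller graph, with the sign reversed. We need the size of the correlations, and we measure it by relative entropy. Section \ref{sec:vertices} follows the sign reversal from each vertex to its children. Section \ref{sec:subsets} uses a similar splitting by a random $W$ to pass from single vertices to unions of whole levels. In Section \ref{sec:main} parity underlies both a monotone coupling and the slow test function.

Several ideas are borrowed. Theorem \ref{theo:vertices} is a form of the entropic independence of Anari, Jain, Koehler, Pham, and Vuong \cite{anari2022}. Second moment estimates for the tree recursion, related to Lemma \ref{lemm:weights}, occur in \cite{efthymiou2023, chen2024, fang2026}. The splitting by a random $W$ is the field dynamics of Chen, Feng, Yin, and Zhang \cite{chen2021}, in the form given by Chen and Eldan \cite{eldan2022}. The decomposition by levels follows \cite{martinelli2004}, and the tensorization steps are classical \cite{ahlswede1976}. Entropic independence and censoring have been combined before by Feng and Yang \cite{feng2025}.

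We use the following notation. The vertices may have different activities $\lambda_v \geq 0$, and then $I$ has weight $\prod_{v \in I} \lambda_v$. The random independent set is $X$, the indicator of $v \in X$ is $X_v$, and $X_A = X \cap A$. Besides $\mu$ we consider a second distribution $\nu$ of $X$, absolutely continuous with respect to $\mu$, and $\mu_v$, $\nu_v$ are the probabilities of $v \in X$. Let $Y$, $Y'$ be generated from $X$, possibly with additional randomness, by the same rule under $\mu$ and $\nu$. Then $K(Y)$ is the relative entropy of the $\nu$-law of $Y$ with respect to its $\mu$-law. Likewise $K(Y \mid Y')$ is the relative entropy of the conditional laws, averaged over the $\nu$-law of $Y'$. Finally, $\psi(x, m) = x \log(x/m) - x + m \geq 0$, and all logarithms are natural.

Relative entropy is nonnegative and jointly convex, and it does not increase when one Markov kernel is applied to both laws. It satisfies the chain rule
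\begin{align}
K(Y, Y' \mid Y'') = K(Y' \mid Y'') + K(Y \mid Y', Y''). \label{eq:chain}
\end{align}
If $Y$ and $Y''$ are independent under $\mu$ given $Y'$, then convexity yields
\begin{align}
K(Y \mid Y') \leq K(Y \mid Y', Y''). \label{eq:cond}
\end{align}

The expansion over occupied subsets in \cite{trinks2010} resembles the following random splitting.

\begin{theo}
\label{theo:split}
Let $0 < \theta \leq 1$, let $X$ have law $\mu$, and let $W$ contain each vertex of $X$ independently with probability $1 - \theta$. Given $W$, the set $X \setminus W$ follows the hard-core model on $G_{-W-N(W)}$ with activities $\theta \lambda_v$.
\end{theo}

\begin{proof}
The possible values $J$ of $X \setminus W$ are the independent sets of $G_{-W-N(W)}$. The probability of the pair $(W, J)$ is $\mu(W \cup J) (1-\theta)^{|W|} \theta^{|J|}$. For fixed $W$ this is proportional to $\prod_{v \in J} \theta \lambda_v$.
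\end{proof}

\section{An inequality for single vertices}
\label{sec:vertices}

Let $G$ be a rooted forest. We write $v^-$ for the parent of $v$ and $\ch(v)$ for the set of its children. For a root we set $X_{v^-} = \mu_{v^-} = \nu_{v^-} = 0$. Define, starting at the leaves,
\begin{align}
R_v = \lambda_v \prod_{c \in \ch(v)} \frac{1}{1+R_c}, \qquad p_v = \frac{R_v}{1+R_v}. \label{eq:recursion}
\end{align}
Then $R_v$ is the odds that $v$ is occupied in the hard-core model on the subtree of $v$. Given the states of all vertices outside this subtree, $v$ is occupied under $\mu$ with probability $p_v (1 - X_{v^-})$. In particular, if $r$ is a root and $v$ a proper descendant of $r$, then
\begin{align}
\Delta(G, r, v) = - p_v \cdot \Delta(G, r, v^-). \label{eq:sign}
\end{align}
This is the parity rule for trees \cite{gutman1991, trinks2010}, together with the factor lost in each step.

In this section and the next we fix $D$ and $\lambda < \Lambda = \Lambda_D$, so that $\lambda < 29$. We call a rooted forest with activities \emph{admissible} if $0 < \lambda_v \leq \lambda$ for all $v$ and, in case $d \leq 4$, every vertex has at most $d$ children. For $d = 5$ the degrees are arbitrary. Deleting vertices and lowering activities preserves admissibility. With $y_v = \log(1+R_v)$, $u_v = \log(\Lambda/R_v)$ and $\eta = \log(\Lambda/\lambda) > 0$, Equation \eqref{eq:recursion} gives
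\begin{align}
u_v \geq \eta + \sum_{c \in \ch(v)} y_c. \label{eq:budget}
\end{align}

\begin{lemm}
\label{lemm:weights}
There is $\rho = \rho(\lambda, D) < 1$ such that every admissible forest has vertex weights $\varphi_v$ with $u_v/2 \leq \varphi_v \leq u_v + 2$ and
\begin{align}
\sum_{c \in \ch(v)} p_c^2 \varphi_c \leq \rho^2 \varphi_v \quad \text{for all } v \in V.
\end{align}
\end{lemm}

\begin{proof}
For $0 < y < \log(1+\Lambda)$ let $p = 1 - e^{-y}$ and $U(y) = \log(\Lambda/(e^y-1)) > 0$. At $y = y_v$ these equal $p_v$ and $u_v$. For real $b$ let $g_b(y) = y - p^2 (U(y) - b)$. From $p' = 1-p$ and $U' = -1/p$ we get
\begin{align*}
g_b' &= 1 + p - 2p(1-p)(U-b), \\
g_b'' &= (1-p) \left[ 3 - 2(1-2p)(U-b) \right].
\end{align*}
As long as $U \geq b$, the product $(1-2p)(U-b)$ decreases while $p < 1/2$ and is nonpositive afterwards. So in this range $g_b$ is first concave and then convex, and it is convex wherever $p \geq 1/2$. Moreover $g_b(y) \to 0$ as $y \to 0$.

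Let $y_0$ be the point where $p$ equals $p_0 = d^{-1/2}$, and let
\begin{align*}
a = y_0 - \frac{p_0(1+p_0)}{2(1-p_0)}.
\end{align*}
Equation \eqref{eq:threshold} says that $U(y_0) = d y_0$. Hence $g_{da}(y_0) = a$ and $g_{da}'(y_0) = 0$. For a given vertex $v$ we abbreviate $t = \sum_{c \in \ch(v)} y_c$ and $S = \sum_{c \in \ch(v)} p_c^2 \varphi_c$.

\emph{Case $d \leq 4$.} For $d = 2, 3, 4$ we have $a = -0.83\ldots$, $-0.21\ldots$, $-0.05\ldots$, so $-2 < da < 0$. Put $\varphi_v = u_v - da$. As $p_0 \geq 1/2$, the minimum of $g_{da}$ on its convex part is $a$. On the concave part $g_{da} \geq \min\{0, a\} = a$. Therefore
\begin{align*}
S = \sum_{c \in \ch(v)} (y_c - g_{da}(y_c)) \leq t - da.
\end{align*}
This is at most $\varphi_v - \eta$ by \eqref{eq:budget}, and at most $16$ because $y_c < 3.5$. Thus $S \leq 16 \varphi_v/(16+\eta)$.

\emph{Case $d = 5$.} Let $y_1 = \log(17/8)$, the point where $p = 9/17$. We have
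\begin{align*}
& a = 0.007373\ldots, \quad y_0 = 0.59278\ldots, \quad y_1 = 0.75377\ldots, \\
& \log \Lambda = 2.75198\ldots, \quad U(y_1) = 2.63419\ldots.
\end{align*}
Put $\varphi_v = u_v - 5a$ if $y_v \leq y_1$, and $\varphi_v = u_v$ otherwise. Then $p_c^2 \varphi_c = y_c - g(y_c)$, where $g = g_{5a}$ up to $y_1$ and $g = g_0$ beyond $y_1$. With $\ell(y) = 0.06 \, (y - 1/2)$ we claim that
\begin{align}
g(y) \geq
\begin{cases}
y/3 & \text{if } y \leq 1/8, \\
\max\{a, \ell(y)\} & \text{if } y > 1/8.
\end{cases} \label{eq:loss}
\end{align}
For $y \leq 1/8$ we use $p \leq y \leq e^y - 1$ and obtain $g(y) \geq y - y^2 \log(\Lambda/y) \geq y/3$. On $[y_0, y_1]$ we have
\begin{align*}
g_{5a}'' \geq \tfrac{8}{17} \, (3 - 2 \cdot 0.106 \cdot 2.93) > 1.1.
\end{align*}
So $y_0$ lies in the convex part, where the minimum is $a$. Since also $g(1/8) \geq 1/24 > a$, it follows that $g \geq a$ on $[1/8, y_1]$. On $[1/8, y_0]$ this suffices, because $a - \ell(y_0) > 0.0018$. On $[y_0, y_1]$ we have
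\begin{align*}
g(y) - \ell(y) \geq 0.0018 - 0.06 \, (y-y_0) + 0.55 \, (y-y_0)^2 \geq 0.0018 - \frac{0.06^2}{2.2} > 0.
\end{align*}
Beyond $y_1$ the function $g_0$ is convex, with $g_0(y_1) > 0.0154 > \ell(y_1) > a$ and $g_0'(y_1) > 0.2$. This proves \eqref{eq:loss}.

Now $S = t - s$ with $s = \sum_{c \in \ch(v)} g(y_c)$. As all $y_c$ are less than $3$, \eqref{eq:loss} gives $s \geq at/3$. If at least five children have $y_c > 1/8$, then $s \geq 5a$. If at most four do, then $s \geq 0.06 \, (t-2)$.

Suppose $y_v \leq y_1$. Then $0.06 \, (u_v - 2) > 0.038 > 5a$, so in both situations $s \geq 5a - 0.06 \, (u_v - t)$. With \eqref{eq:budget} we get
\begin{align*}
S \leq u_v - 5a - 0.94 \, (u_v - t) \leq \varphi_v - 0.94 \, \eta.
\end{align*}
If $y_v > y_1$, the final bound holds as well, since $S \leq t \leq \varphi_v - \eta$. For $\varphi_v \leq 30$ we conclude that $S \leq (1 - \eta/32) \varphi_v$. For $\varphi_v > 30$ we have instead
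\begin{align*}
S &\leq (1 - a/3) \, t \leq (1 - a/3)(\varphi_v + 5a) \leq (1 - a/6) \, \varphi_v. \qedhere
\end{align*}
\end{proof}

The weights allow us to control all single vertices simultaneously.

\begin{theo}
\label{theo:vertices}
There is $C_1 = C_1(\lambda, D)$ such that for every admissible forest and every $\nu$,
\begin{align}
\sum_{v \in V} \psi(\nu_v, \mu_v) \leq C_1 \cdot K(X).
\end{align}
\end{theo}

\begin{proof}
By continuity we may assume that $\nu$ is positive on all independent sets. Let
\begin{align*}
m_v = p_v (1 - \nu_{v^-}), \quad z_v = \nu_v - m_v, \quad \delta_v = \nu_v - \mu_v, \quad \psi_v = \psi(\nu_v, m_v),
\end{align*}
with $\delta_{v^-} = 0$ for a root. Since $\mu_v = p_v (1 - \mu_{v^-})$, deviations propagate as in Equation \eqref{eq:sign}:
\begin{align}
\delta_v = z_v - p_v \delta_{v^-}. \label{eq:propagate}
\end{align}
Apply the chain rule to the vertices in order of depth, and then \eqref{eq:cond}. Because $K(X_v \mid X_{v^-}) = \psi_v + \psi(1 - \nu_{v^-} - \nu_v, 1 - \nu_{v^-} - m_v)$, we obtain
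\begin{align}
K(X) \geq \sum_{v} K(X_v \mid X_{v^-}) \geq \sum_{v} \psi_v. \label{eq:lower}
\end{align}

Taylor's formula gives $\psi_v = z_v^2 \int_0^1 (1-t)/(m_v + t z_v) \, dt$. The denominator is at most $p_v + t|z_v| \leq p_v + t$. Integrating over $[0,1]$ and over $[0, 1/2]$, respectively, we find
\begin{align}
\psi_v \geq \frac{z_v^2}{2(p_v + |z_v|)}, \qquad
\psi_v \geq \frac{z_v^2}{2} \log\Bigl(1 + \frac{1}{2p_v}\Bigr) \geq \frac{z_v^2}{4} \log\Bigl(1 + \frac{1}{p_v}\Bigr). \label{eq:taylor}
\end{align}

Let $\|x\|^2 = \sum_v \varphi_v x_v^2$. By Lemma \ref{lemm:weights} the vector $(p_v \delta_{v^-})_v$ has norm at most $\rho \|\delta\|$, so \eqref{eq:propagate} implies $\|\delta\| \leq \|z\|/(1-\rho)$. Furthermore $\varphi_v \leq 2 + \log(29/p_v) \leq 9 \log(1 + 1/p_v)$. With \eqref{eq:lower} and \eqref{eq:taylor} this yields
\begin{align}
\|\delta\|^2 \leq 36 \, (1-\rho)^{-2} K(X). \label{eq:hardy}
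\end{align}

Next, $\log x \leq x - 1$ and $1 - \mu_{v^-} \geq 1/(1+\lambda) > 1/30$ give
\begin{align*}
\psi(\nu_v, \mu_v) - \psi_v &= \nu_v \log \frac{m_v}{\mu_v} - (m_v - \mu_v) \leq \frac{\delta_v (m_v - \mu_v)}{\mu_v} \\
&= - \frac{\delta_v \delta_{v^-}}{1 - \mu_{v^-}} \leq 30 \left( |z_v \delta_{v^-}| + p_v \delta_{v^-}^2 \right).
\end{align*}
If $|z_v| \leq p_v$, the first bound in \eqref{eq:taylor} shows $|z_v \delta_{v^-}| \leq 2 \sqrt{p_v \psi_v} \, |\delta_{v^-}| \leq \psi_v + p_v \delta_{v^-}^2$. Otherwise it shows $|z_v \delta_{v^-}| \leq |z_v| \leq 4 \psi_v$. Hence $\psi(\nu_v, \mu_v) \leq 121 \, \psi_v + 60 \, p_v \delta_{v^-}^2$. We sum over $v$ and use $\sum_{c \in \ch(w)} p_c \leq \sum_{c \in \ch(w)} y_c \leq u_w \leq 2 \varphi_w$. The result is
\begin{align*}
\sum_v \psi(\nu_v, \mu_v) \leq 121 \, K(X) + 120 \, \|\delta\|^2,
\end{align*}
and \eqref{eq:hardy} completes the proof.
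\end{proof}

\section{An extension to vertex subsets}
\label{sec:subsets}

Let $L_i$ be the set of vertices of depth $i$. For $j \in \{0, 1, 2\}$ let $B_j$ be the union of the levels $L_i$ with $i \equiv j \pmod 3$. Every component of $G_{-B_j}$ is a star. Our aim is to show that for at least one $j$ a fixed fraction of $K(X)$ remains when $X_{B_j}$ is given. We begin with small activities.

\begin{lemm}
\label{lemm:pair}
Let $G$ be a tree with root $w$ and activities in $[0, 1/32]$, and let $Y = X_{L_2}$. Then for every $\nu$,
\begin{align}
\tfrac{1}{2} K(X_w) + \tfrac{7}{8} K(Y) \leq K(X_w, Y).
\end{align}
\end{lemm}

\begin{proof}
Expectations and norms refer to $\mu$, and $\E_0$ is the expectation given $X_w = 0$. Let $\pi = \mu(X_w = 1 \mid Y)$, so that $\E \pi = p_w$. For a child $c$ of $w$ let $\xi_c = 1$ if $c$ has a neighbor in $Y$, and $\xi_c = 1/(1+\lambda_c)$ otherwise. Then $r = \pi/(1-\pi)$ equals $\lambda_w \prod_c \xi_c$, and the $\xi_c$ are independent given $X_w = 0$. Every function $f$ of $Y$ satisfies $\E f = (1-p_w) \E_0[(1+r) f]$. The choices $f = \pi$ and $f = \pi^8$ give $\E_0 r = R_w$ and $\E \pi^8 \leq \E_0 r^8$.

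By convexity $x^8 \leq 1 - 4(1-x)$ on $[4/5, 1]$. With Bernoulli's inequality we get $\E_0 \xi_c^8 \leq (\E_0 \xi_c)^4$, and thus $\E \pi^8 \leq \lambda_w^4 R_w^4$. Since $R_w \leq \lambda_w \leq 1/32$, it follows that
\begin{align}
7 \, \|\pi - p_w\|_8^2 \leq 28 \, \|\pi\|_8^2 \leq \tfrac{7}{8} R_w \leq \frac{R_w}{(1+R_w)^2} = \Var X_w. \label{eq:moment}
\end{align}

For $m > 0$ and $\E \zeta = 0$ we have the standard inequality $\|m + \zeta\|_8^2 \leq m^2 + 7 \|\zeta\|_8^2$. Indeed, the function $t \mapsto \|m + t\zeta\|_8^2$ has derivative $0$ at $t = 0$, and by H\"older's inequality its second derivative is at most $14 \|\zeta\|_8^2$.

Let $f_1$ and $f_2$ be the densities of the $\nu$-laws of $X_w$ and of $Y$ with respect to the $\mu$-laws. Write $f_1^{1/2} = m + b (X_w - p_w)$. By \eqref{eq:moment},
\begin{align*}
\bigl\| \E[f_1^{1/2} \mid Y] \bigr\|_8^2 = \|m + b(\pi - p_w)\|_8^2 \leq m^2 + b^2 \Var X_w = \E f_1 = 1.
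\end{align*}
H\"older's inequality now shows that $f = f_1^{1/2} f_2^{7/8}$ has $\E f \leq 1$. The claim follows from the variational bound $K(X_w, Y) \geq \E_\nu \log f - \log \E f$.
\end{proof}

\begin{lemm}
\label{lemm:small}
Let $G$ be a rooted forest with activities in $[0, 1/32]$. Then for every $\nu$,
\begin{align}
K(X) \leq 8 \sum_{j=0}^{2} K(X \mid X_{B_j}).
\end{align}
\end{lemm}

\begin{proof}
Let $P_i$ be the restriction of $X$ to the depths less than $i$, and put
\begin{align*}
a_i = K(X_{L_i} \mid P_i), \qquad b_i = K(X_{L_i} \mid X_{L_{i+2}}, P_i).
\end{align*}
The chain rule gives $K(X) = \sum_i a_i$.

For $w \in L_i$ let $Y_w$ be the restriction of $X$ to the grandchildren of $w$. Given $P_i$, the pairs $(X_w, Y_w)$ are independent under $\mu$. Each is distributed as in Lemma \ref{lemm:pair}, with $\lambda_w$ replaced by $0$ if $w^-$ is occupied. We expand $K(X_{L_i}, X_{L_{i+2}} \mid P_i)$ by the chain rule over these pairs and apply the lemma to each term. By \eqref{eq:cond} we may then drop the earlier $Y$'s from the condition of each $X_w$, and the earlier $X$'s from the condition of each $Y_w$. This gives
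\begin{align*}
\tfrac{1}{2} a_i + \tfrac{7}{8} K(X_{L_{i+2}} \mid P_i) \leq K(X_{L_i}, X_{L_{i+2}} \mid P_i) = b_i + K(X_{L_{i+2}} \mid P_i).
\end{align*}
As $K(X_{L_{i+2}} \mid P_i) \leq a_i + a_{i+1} + a_{i+2}$, we get $a_i \leq 2 b_i + (a_i + a_{i+1} + a_{i+2})/4$. Summation over $i$ yields $K(X) \leq 8 \sum_i b_i$.

If $i \equiv j+1 \pmod 3$, then $L_{i+2} \subseteq B_j$. Under $\mu$, the level $L_{i+2}$ separates $L_i$ from all deeper levels. So the chain rule and \eqref{eq:cond} give
\begin{align*}
K(X \mid X_{B_j}) &\geq \sum_{i \equiv j+1} K(X_{L_i} \mid X_{B_j}, P_i) \geq \sum_{i \equiv j+1} b_i. \qedhere
\end{align*}
\end{proof}

The splitting of Theorem \ref{theo:split} reduces all admissible activities to small ones. Its cost is measured by single vertices of the graphs $G_{-W-N(W)}$.

\begin{theo}
\label{theo:subsets}
There is $C_2 = C_2(\lambda, D)$ such that for every admissible forest and every $\nu$,
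\begin{align}
K(X) \leq C_2 \sum_{j=0}^{2} K(X \mid X_{B_j}).
\end{align}
\end{theo}

\begin{proof}
Again we may assume that $\nu$ is positive. Give the vertices independent exponential clocks of rate $1$, and let $W_s$ consist of the vertices of $X$ whose clock has rung by time $s$. This is the set of Theorem \ref{theo:split} for $\theta = e^{-s}$. The chain rule gives
\begin{align}
K(X) = K(W_s) + K(X \mid W_s), \label{eq:split}
\end{align}
and $K(W_s) \to 0$ as $s \to 0$.

For $s > 0$ let $\nu^s$ and $\mu^s$ be the two laws of $W_s$, and $f = \nu^s/\mu^s$. For $v \notin W \cup N(W)$ put
\begin{align*}
\alpha = \nu(v \in X \mid W_s = W), \quad \beta = \mu(v \in X \mid W_s = W), \quad x = \frac{f(W \cup \{v\})}{f(W)}.
\end{align*}
Probability flows from $W$ to $W \cup \{v\}$ at rate $\nu^s(W) \alpha$ under $\nu$ and at rate $\mu^s(W) \beta$ under $\mu$. Hence
\begin{align*}
\frac{d}{ds} K(W_s) &= \sum_W \nu^s(W) \sum_v \left[ \alpha \log x - \beta (x-1) \right] \\
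&\leq \sum_W \nu^s(W) \sum_v \psi(\alpha, \beta) \leq C_1 \cdot K(X \mid W_s).
\end{align*}
The first inequality maximizes over $x$. The second is Theorem \ref{theo:vertices} for the admissible forest $G_{-W-N(W)}$ with activities $e^{-s} \lambda_v$. Together with \eqref{eq:split} this implies $K(X \mid W_s) \geq e^{-C_1 s} K(X)$.

Take $s = \log 1000$. Given $W_s$, the $\mu$-law of $X \setminus W_s$ is a hard-core model on $G$ with activity $0$ on $W_s \cup N(W_s)$ and activities below $1/32$ elsewhere. So Lemma \ref{lemm:small} applies and gives
\begin{align*}
K(X \mid W_s) \leq 8 \sum_j K(X \mid X_{B_j}, W_s).
\end{align*}
Finally, $K(X \mid X_{B_j}, W_s) \leq K(X, W_s \mid X_{B_j}) = K(X \mid X_{B_j})$. Thus $C_2 = 8 \cdot 1000^{C_1}$ has the required property.
\end{proof}

\section{Main theorem}
\label{sec:main}

On a star with many leaves, the first update of an occupied center removes only a small fraction of the entropy. We therefore consider two phases together. Let $q = 1 - 1/e$ and $c_0 = q/(1+\lambda)$.

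\begin{lemm}
\label{lemm:star}
Let $G$ be a star with center $w$, leaf set $L$ and activities in $[0, \lambda]$. Let $X'$ arise from $X$ by first updating $w$ with probability $q$ and then updating each leaf independently with probability $q$. Then for every $\nu$,
\begin{align}
K(X') \leq (1 - c_0^2) \cdot K(X).
\end{align}
\end{lemm}

\begin{proof}
Let $S$ be the random set of updated leaves. The first phase is a mixture of two kernels, one of which has weight $c_0$ and makes $w$ unoccupied whatever $X$ is. After this kernel, $X'$ is generated from $X_{L \setminus S}$ alone. Joint convexity therefore gives
\begin{align*}
K(X') \leq (1-c_0) K(X) + c_0 \, \E_S K(X_{L \setminus S}).
\end{align*}
Since $K(X_L) \leq K(X)$, it suffices to prove $\E_S K(X_L \mid X_{L \setminus S}) \geq c_0 K(X_L)$.

We use the perturbation argument of Holley and Stroock \cite{holley1987}. Let $\mu_L$ be the $\mu$-law of $X_L$, and $f$ the density of the $\nu$-law. For a law $m$ of $X_L$ and $A \subseteq L$, let $\Ent_m(f \mid A)$ be the minimum of $\E_m \psi(f, g)$ over all nonnegative functions $g$ of $X_A$. The minimum is attained at the conditional expectation of $f$, so $\Ent_{\mu_L}(f \mid A) = K(X_L \mid X_A)$.

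Let $m$ be the product law given by the activities of the leaves. For a product law, \eqref{eq:chain} and \eqref{eq:cond} bound the relative entropy on $L \setminus S$ by the sum of those terms of the chain rule for $L$ that belong to $L \setminus S$. Averaging over $S$ gives $\E_S \Ent_m(f \mid L \setminus S) \geq q \Ent_m(f \mid \emptyset)$. The laws $\mu_L$ and $m$ differ only by the extra weight $1 + \lambda_w$ of the empty set, so $z m \leq \mu_L \leq z(1+\lambda) m$ for some $z > 0$. As $\psi \geq 0$, we conclude that
\begin{align*}
\E_S K(X_L \mid X_{L \setminus S}) &\geq z q \Ent_m(f \mid \emptyset) \geq \frac{q}{1+\lambda} K(X_L). \qedhere
\end{align*}
\end{proof}

To compare such a schedule with the Glauber dynamics we order the independent sets by parity. Let $V_0$ and $V_1$ be the sets of vertices of even and odd depth. We write $I \preceq J$ if $I \cap V_0 \subseteq J$ and $J \cap V_1 \subseteq I$. The largest element is $V_0$, the smallest is $V_1$, and an update with common randomness preserves the order. The censoring inequality of Peres and Winkler for monotone systems reads as follows in this case.

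\begin{theo}[{\cite[Theorem 1.1]{peres2013}}]
\label{theo:censor}
Start from $V_0$ and update a fixed sequence of vertices. The resulting law is stochastically dominated, with respect to $\preceq$, by the law obtained from any fixed subsequence. The same holds for the start $V_1$ and the reverse order.
\end{theo}

The slow examples are trees in which the odds stay close to a fixed point of \eqref{eq:recursion}. Their construction is adapted from \cite{restrepo2014}.

\begin{lemm}
\label{lemm:trees}
Let $\lambda > 0$, let $R > 0$ solve $R(1+R)^d = \lambda$, and let $p = R/(1+R)$. There is $c > 0$ with the following property. For every $h$ there is a rooted tree with activity $\lambda$, with at most $d$ children per vertex and with $d^h \leq n \leq (d+2) d^h$ vertices, whose levels $0, \ldots, h$ form a complete $d$-ary tree $T$, such that $\prod_{v \in P} p_v \geq c \, p^{|P|}$ for the vertex set $P$ of every descending path in $T$.
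\end{lemm}

\begin{proof}
We construct rooted trees $T_i^-$ and $T_i^+$ whose roots have odds $R_i^- \leq R \leq R_i^+$. Let $T_0^+$ be a single vertex and $T_0^-$ a root with $d$ leaves.

Given $T_i^-$ and $T_i^+$, attach $k$ copies of $T_i^+$ and $d-k$ copies of $T_i^-$ to a new root. The odds of the new root do not increase with $k$. They are at least $R$ for $k = 0$ and at most $R$ for $k = d$. So two consecutive values of $k$ give trees $T_{i+1}^+$ and $T_{i+1}^-$ as required. The numbers $\gamma_i = \log(R_i^+/R_i^-)$ satisfy
\begin{align*}
\gamma_{i+1} = \log \frac{1+R_i^+}{1+R_i^-} \leq \frac{\lambda}{1+\lambda} \gamma_i.
\end{align*}
In $T_h^+$ a vertex $v$ of depth $j \leq h$ has $|\log(p_v/p)| \leq |\log(R_v/R)| \leq \gamma_{h-j}$. Hence this tree has the stated property with $c = \exp(-\sum_i \gamma_i)$.
\end{proof}

\begin{theo}
\label{theo:main}
Let $D \in \{3, 4, \ldots\} \cup \{\infty\}$ and $\lambda > 0$. There are constants $C, c > 0$, depending only on $\lambda$ and $D$, such that the following holds. If $\lambda < \Lambda_D$, then every forest with $n$ vertices and maximum degree at most $D$ satisfies
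\begin{align}
\trel \leq C n, \qquad \tmix(\varepsilon) \leq C n \log(n/\varepsilon) \quad \text{for } 0 < \varepsilon \leq 1/2.
\end{align}
Otherwise there are arbitrarily large trees of maximum degree at most $\min\{D, 6\}$ with
\begin{align}
\min\{\trel, \tmix\} \geq
\begin{cases}
c \, n \log^2 n & \text{if } \lambda = \Lambda_D, \\
c \, n^{1+c} & \text{if } \lambda > \Lambda_D.
\end{cases}
\end{align}
\end{theo}

\begin{proof}
First let $\lambda < \Lambda_D$. We root each component at a vertex of degree at most $1$, which makes the forest admissible. We run the dynamics in continuous time, where each vertex is updated at rate $1$.

The \emph{censored} dynamics works in rounds of length $2$ and chooses $j \in \{0,1,2\}$ uniformly at random for each round. In the first half of the round it carries out only the updates at depths $\equiv j+1 \pmod 3$, and in the second half only those at depths $\equiv j+2 \pmod 3$.

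Fix $j$, let $X$ have law $\nu$, and let $X'$ be the state after one round. Then $X'_{B_j} = X_{B_j}$. Given $X_{B_j}$, the law $\mu$ is a product over the stars of $G_{-B_j}$, where vertices with an occupied neighbor in $B_j$ have activity $0$. (A root updated in the second half counts as a leaf of a center with activity $0$.) On each star the round acts independently as in Lemma \ref{lemm:star}.

Let $X^k$ and $X'^k$ be the states of the $k$-th star. The earlier outputs $X'^{<k}$ are generated from $X^{<k}$ and $X_{B_j}$ by independent randomness. So \eqref{eq:cond} and Lemma \ref{lemm:star} give
\begin{align*}
K(X'^k \mid X'^{<k}, X_{B_j}) \leq K(X'^k \mid X^{<k}, X_{B_j}) \leq (1-c_0^2) \, K(X^k \mid X^{<k}, X_{B_j}).
\end{align*}
Summing over $k$ and adding $K(X_{B_j})$ we get $K(X') \leq K(X) - c_0^2 K(X \mid X_{B_j})$. Now we average over $j$. By convexity and Theorem \ref{theo:subsets}, one round multiplies the relative entropy with respect to $\mu$ by at most $1 - \omega$, where $\omega = c_0^2/(3C_2)$.

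Every deterministic start has relative entropy at most $Mn$, where $M = \log((1+\lambda)/\min\{1, \lambda\})$. By Pinsker's inequality, after $N$ rounds the censored dynamics is within total variation distance $\tau = \sqrt{Mn} \, (1-\omega)^{N/2}$ of $\mu$.

Let $X^+$ and $X^-$ be the states at time $2N$ of the uncensored dynamics, started from $V_0$ and $V_1$ and driven by the same randomness. Then $X^- \preceq X^+$. We apply Theorem \ref{theo:censor} conditionally on the update times and the choices of $j$. For $v \in V_0$ it gives $\E X_v^+ \leq \mu_v + \tau$ and $\E X_v^- \geq \mu_v - \tau$. For $v \in V_1$ the same holds with $X^+$ and $X^-$ exchanged. Thus $X^+ \neq X^-$ has probability at most $2n\tau$.

The number of updates up to time $2N$ is independent of the updated vertices and their coins, and it is at most $4Nn$ with probability at least $1/2$. Two chains that have met stay together. So in discrete time they differ after $4Nn$ steps with probability at most $4n\tau$. Every other chain lies between them. Hence after $4Nn$ steps the distance to $\mu$ is at most
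\begin{align*}
4 \sqrt{M} \, n^{3/2} (1-\omega)^{N/2}
\end{align*}
from every start, which proves the bound on $\tmix(\varepsilon)$. Letting $N \to \infty$ shows that all nontrivial eigenvalues have modulus at most $(1-\omega)^{1/(8n)}$, which proves the bound on $\trel$.

Now let $\lambda \geq \Lambda_D$ and take the trees of Lemma \ref{lemm:trees}. By \eqref{eq:threshold}, the number $\kappa = d p^2$ equals $1$ if $\lambda = \Lambda_D$ and exceeds $1$ otherwise. Let $|v|$ be the depth of $v$. We choose the signs of the test function according to the parity rule:
\begin{align*}
F = \sum_{v \in T} (-p)^{|v|} X_v.
\end{align*}
The variables $\zeta_v = X_v - p_v(1 - X_{v^-})$, taken in order of depth, are martingale differences under $\mu$. Their variances $p_v(1-p_v)(1-\mu_{v^-})$ are bounded below, because $\lambda/(1+\lambda)^d \leq R_v \leq \lambda$. Iterating $X_v - \mu_v = \zeta_v - p_v (X_{v^-} - \mu_{v^-})$ we get
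\begin{align*}
F - \E F = \sum_{v \in T} b_v \zeta_v, \qquad b_v = (-1)^{|v|} \sum_{w} p^{|w|} \prod_{x \in P(v,w)} p_x.
\end{align*}
Here $w$ runs over $v$ and its descendants in $T$, and $P(v,w)$ is the path from $v$ to $w$ without $v$. Lemma \ref{lemm:trees} bounds $|b_v|$ from below by a constant times $p^{|v|} \sum_{k=0}^{h-|v|} \kappa^k$. So for some $c' > 0$,
\begin{align}
\Var F \geq c' \sum_{j=0}^{h} \kappa^j \Bigl( \sum_{k=0}^{h-j} \kappa^k \Bigr)^2, \qquad
\sum_{v \in T} p^{2|v|} \Var X_v \leq \sum_{j=0}^{h} \kappa^j. \label{eq:test}
\end{align}
The Dirichlet form of $F$ is $\frac{1}{n} \sum_v \E \Var(F \mid X_{V \setminus \{v\}})$, which is at most $\frac{1}{n} \sum_{v \in T} p^{2|v|} \Var X_v$. Therefore $\trel/n$ is at least the quotient of the two right-hand sides in \eqref{eq:test}. This quotient has order $h^2$ if $\kappa = 1$. If $\kappa > 1$, the term $j = 0$ alone shows that it is at least $c' \kappa^h$. Since $h = \log_d n - O(1)$, the bounds on $\trel$ follow. They carry over to $\tmix$ by the inequality $\tmix \geq (\trel - 1) \log 2$ \cite[Section 12.2]{levin2017}.
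\end{proof}

The theorem also determines when the normalized Merrifield-Simmons terms form a bounded matrix. This property is the spectral independence studied in \cite{efthymiou2023, chen2024}.

\begin{coro}
\label{coro:spectral}
The largest eigenvalue of the matrix with entries
\begin{align}
\frac{|\Delta(G, u, v)|}{\sqrt{\Delta(G, u, u) \cdot \Delta(G, v, v)}}, \qquad u, v \in V,
\end{align}
is bounded over all forests $G$ of maximum degree at most $D$ if and only if $\lambda < \Lambda_D$.
\end{coro}

\begin{proof}
By Equation \eqref{eq:sign}, changing the signs of the rows and columns in $V_1$ turns this matrix into the correlation matrix of the $X_v$. Its largest eigenvalue is the maximum of $\Var(\sum_v a_v X_v) / \sum_v a_v^2 \Var X_v$. The estimate of the Dirichlet form above applies to every linear function, so this maximum is at most $\trel/n$. For $\lambda \geq \Lambda_D$ it is unbounded by \eqref{eq:test}.
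\end{proof}

The case $D = \infty$ of Theorem \ref{theo:main} answers Problem \ref{prob:trees}. In particular, the Glauber dynamics samples a uniformly random independent set of any tree in $O(n \log n)$ steps.

\end{document}
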